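\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{FEI}{Fourier Entropy--Influence Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathop{\mathbb E}}
\newcommand{\cube}[1]{\{-1,1\}^{#1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\conv}{conv}
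\DeclareMathOperator{\sign}{sign}

\title{Learning circuits with few negations in optimal time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Circuits with $t$ negation gates are known to be learnable to error $\eps$ under the uniform distribution in time $n^{O(2^t\sqrt n/\eps)}$, and to require $2^{\Omega(2^t\sqrt n/\eps)}$ membership queries. We close this gap with a query algorithm that runs in time $2^{O(2^t\sqrt n/\eps)}$. Already for monotone functions ($t=0$), this removes the factor $\log n$ from the exponent in the 1996 bound of Bshouty and Tamon. More generally, we learn every Boolean function of total influence $K$ in time $\poly(n)\cdot 2^{O(K/\eps)}$, and we learn this class agnostically in time $\poly(n)\cdot 2^{O_\eps(K)}$. These are the running times that the Fourier Entropy--Influence conjecture would give, and we obtain them unconditionally. The best previous exponent was $O_\eps(K\log K)$. Our algorithm reads the target on a union of product grids and reconstructs it one block of coordinates at a time.
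\end{abstract}

\section{Introduction}

A Boolean function is \emph{monotone} if raising an input bit never lowers its value, or equivalently if some circuit of \textsf{AND} and \textsf{OR} gates computes it. How fast such functions can be learned under the uniform distribution is a basic question of learning theory. Bshouty and Tamon \cite{BT96} showed that error $\eps$ can be reached in time $n^{O(\sqrt n/\eps)}$. Later algorithms are proper and agnostic \cite{LRV22,LV23}, but they too have logarithmic factors in the exponent.

Blais, Canonne, Oliveira, Servedio and Tan \cite{BCOST15} studied the class $\mathcal C^n_t$ of $n$-variable functions computed by circuits of any size with at most $t$ negation gates. They extended the upper bound to $n^{O(2^t\sqrt n/\eps)}$. They also proved that $2^{\Omega(2^t\sqrt n/\eps)}$ membership queries are necessary whenever $t\le\frac1{28}\log n$ and $n^{-1/12}\le\eps\le\frac12-\Omega(1)$. The two exponents differ by a factor $\log n$. We show that the lower bound is the correct one, for running time as well as for queries.

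Throughout, learning is under the uniform distribution and with membership queries. A learner must succeed with probability at least $0.9$, and its hypothesis is a Boolean circuit.

\subsection{The logarithmic gap: total influence and Fourier concentration.}

The \emph{total influence} of $f\colon\cube n\to\{-1,1\}$ is $\Inf(f)=\sum_i\Pr_x[f(x)\ne f(x^{\oplus i})]$, where $x^{\oplus i}$ is $x$ with bit $i$ flipped. The upper bounds of \cite{BT96,BCOST15} rest on one property of $\mathcal C^n_t$, proved in \cite{BCOST15}: its members have total influence $O(2^t\sqrt n)$. A function of total influence $K$ has all but $\eps$ of its Fourier weight in degree at most $K/\eps$. The factor $\log n$ comes from the number of characters of that degree.

The natural way to remove it is to show that only $2^{O(K/\eps)}$ of these characters matter, and to find them with the algorithm of Kushilevitz and Mansour \cite{KM93}. This would follow from a conjecture of Friedgut and Kalai \cite{FK96}.

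\begin{FEI}
Every $f\colon\cube n\to\{-1,1\}$ satisfies $\sum_S\hat f(S)^2\log(1/\hat f(S)^2)=O(\Inf(f))$.
\end{FEI}

The conjecture is open; see \cite{PS26} for its current status. Kelman, Kindler, Lifshitz, Minzer and Safra \cite{KKLMS20} proved concentration on $2^{O_\eps(K\log K)}$ characters. Using \cite{GKK08}, they deduced that functions of total influence $K$ can be learned, even agnostically, in time $\poly(n)\cdot2^{O_\eps(K\log K)}$. At $K=\sqrt n$ the gap of $\log n$ remains.

\subsection{Our results}

We obtain the conjectured running time without proving Fourier concentration. In all statements, $K\ge1$ and $0<\eps\le1/2$.

\begin{theorem}\label{thm:main}
Boolean functions on $n$ variables with total influence at most $K$ can be learned to error $\eps$, with non-adaptive membership queries, in time $\poly(n)\cdot2^{O(K/\eps)}$.
\end{theorem}

Together with the influence bound and the lower bound of \cite{BCOST15}, this determines the complexity of learning circuits with few negations.

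\begin{corollary}\label{cor:neg}
The class $\mathcal C^n_t$ can be learned to error $\eps$ in time $2^{O(2^t\sqrt n/\eps)}$. For $t\le\frac1{28}\log n$ and $n^{-1/12}\le\eps\le\frac12-\Omega(1)$, the optimal running time is therefore $2^{\Theta(2^t\sqrt n/\eps)}$.
\end{corollary}

Monotone functions of $\lfloor K^2\rfloor$ variables have total influence at most $K$. So the exponent in Theorem~\ref{thm:main} is also optimal, for $K\le\sqrt n$ and $\eps$ in the corresponding range.

The algorithm tolerates arbitrary corruption of the target, at the price of a factor in the exponent that depends only on $\eps$.

\begin{theorem}\label{thm:agn}
There is an algorithm that makes non-adaptive queries to an arbitrary $g\colon\cube n\to\{-1,1\}$, runs in time $\poly(n)\cdot2^{O((K/\eps)\log^{12}(1/\eps))}$, and with probability at least $0.99$ outputs $h$ such that
\[
\Pr_x[h(x)\ne g(x)]\le\min_{f:\ \Inf(f)\le K}\Pr_x[f(x)\ne g(x)]+\eps .
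\]
\end{theorem}

For constant $\eps$ this is polynomial time for all $K=O(\log n)$, whereas \cite{KKLMS20} reaches $K=O(\log n/\log\log n)$. It is time $2^{O(2^t\sqrt n)}$ for $\mathcal C^n_t$. By Boppana's influence bound \cite{Bop97}, it is time $\poly(n)\cdot2^{O(\log^{D-1}s)}$ for circuits of size $s$ and constant depth $D$. We have not tried to optimize the exponent $12$.

Since the hypothesis is a circuit, we also get a statement that does not mention learning.

\begin{corollary}\label{cor:circ}
Every Boolean function of total influence at most $K$ is $\eps$-close to a Boolean circuit of size $2^{O(K/\eps)}$.
\end{corollary}

The proof has two parts. In Section~\ref{sec:struct} we approximate low-influence functions by members of a ``dictionary'' whose size is doubly exponential in the influence. That is far too large to search, so it does not by itself give a fast algorithm. In Section~\ref{sec:learn} we use such dictionaries only on small random blocks of coordinates, and combine the blocks. The main difficulty is that the errors of the blocks add up, while making each of them negligible costs too many queries. We resolve it by letting expensive computations act \emph{with a delay}, and showing that delays are cheap on average.

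Several ingredients are borrowed. Random partitions are used to lower degrees in \cite{BK97,KKLMS20}. Block-by-block reconstruction is how product codes are decoded \cite{Eli54,GGR11}, and our division of the query budget among blocks is a nonlinear version of Smolyak's sparse grids \cite{Smo63}. We also use the energy increment of \cite{FK99,TTV09}, the conditioning argument of \cite{Mon08,RT12}, and projected gradient steps as in \cite{GKK08}. The optimal dependence on $\eps$ comes from hardness amplification (compare \cite{FLS11}), which is also the tool behind the lower bound of \cite{BCOST15}.

\section{Structural facts about approximating functions of low total influence}\label{sec:struct}

Functions on $\cube V$ are real-valued. We write $\ip fg=\E[fg]$, and $\|\cdot\|$ and $\dist$ refer to this inner product. A function is \emph{bounded by $R$} if its values lie in $[-R,R]$, and \emph{bounded} if this holds with $R=1$. \emph{Clipping} to an interval moves each value to the nearest point of the interval. It does not increase the distance to any function with values in that interval. Logarithms are to base $2$.

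For $X\subseteq V$ and $y\in\cube{V\setminus X}$, the \emph{fiber} $F|_{X,y}$ is the function $F(\cdot,y)$ on $\cube X$. We write $F_X=\E_yF|_{X,y}$. Let $D_iF(x)=(F(x)-F(x^{\oplus i}))/2$, and extend total influence by $\Inf(F)=\sum_i\E|D_iF|$. For bounded $F$ we have $\sum_S|S|\hat F(S)^2\le\Inf(F)$. The noise operator $U_\rho$ multiplies $\hat F(S)$ by $\rho^{|S|}$.

\subsection{A weight that splits over random blocks.}

For $d\ge1$ and bounded $F$, put
\[
\Phi_d(F)=1+\frac{\Inf(F)}d+\sum_S\Big(1+\frac1d\Big)^{|S|}\hat F(S)^2 .
\]
This quantity is non-increasing in $d$, and it does not increase when $F$ is replaced by $F_X$.

\begin{fact}\label{fact:split}
Let $1\le B\le d$. If $X$ contains each coordinate independently with probability $1/B$ and $y$ is uniform, then $\E\Phi_{d/B}(F|_{X,y})=\Phi_d(F)$.
\end{fact}

\begin{proof}
The expected influence of the fiber is $\Inf(F)/B$. By Parseval, the last term of $\Phi_{d/B}(F|_{X,y})$ has average $\sum_S(1+B/d)^{|S\cap X|}\hat F(S)^2$ over $y$. Finally, $\E_X(1+B/d)^{|S\cap X|}=(1+1/d)^{|S|}$.
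\end{proof}

The next lemma is Friedgut's junta argument \cite{Fri98} in the form we need. It is proved in Appendix~\ref{ap:crude}.

\begin{lemma}\label{lem:crude}
Let $F$ be bounded, let $d,v\ge1$ be integers, and let $k=dv$. There is a set $J$ of at most $2^{10k}$ coordinates such that the Fourier weight of $F$ outside $\{S\subseteq J:|S|\le k\}$ is at most $2^{-v}\Phi_d(F)$. This family has at most $2^{11k^2}$ members.
\end{lemma}

\subsection{Small dictionaries.}

\begin{definition}
A \emph{dictionary of size $m$} is a set $\cD$ of at most $2^m$ bounded functions, each of at most $m$ variables. A \emph{copy} on $V$ of $\phi\in\cD$ is obtained by substituting for each variable of $\phi$ a constant $\pm1$ or a literal $\pm x_i$ with $i\in V$. We write $\cD[V]$ for the set of all copies, so that $|\cD[V]|\le(4|V|+4)^m$.
\end{definition}

Lemma~\ref{lem:crude} yields a dictionary $\mathcal L_{d,v}$. It consists of the polynomials of degree at most $k=dv$ in $2^{10k}$ variables whose coefficients are multiples of $2^{-7k^2}$ in $[-1,1]$, clipped to $[-1,1]$. It has size $2^{15d^2v^2}$, and
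\begin{equation}\label{eq:crude}
\dist(F,\mathcal L_{d,v}[V])^2\le2^{1-v}\Phi_d(F).
\end{equation}
We need the exponent to be linear in $d$.

\begin{theorem}\label{thm:dict}
There is a constant $C_1\ge1$ with the following property. Let $d$ be a power of two, let $u\ge1$ be an integer, and let $m=2^{C_1du^2}$. In time $2^m$ one can sample a random dictionary $\cD$ of size $m$, as a list of truth tables, such that for every $V$ and every bounded $F$ on $\cube V$,
\[
\E\dist(F,\cD[V])^2\le2^{-u}\Phi_d(F).
\]
\end{theorem}

The proof uses two lemmas, proved in Appendices~\ref{ap:row} and~\ref{ap:names}. The first turns a sequence of approximations to $f$ into a sequence determined by few sampled values. Older inputs are sampled more heavily. It is essential that both sums on the right-hand side have coefficient $1$.

\begin{lemma}\label{lem:row}
Let $N\ge1$ and $0<\eta\le1/2$. Let $\cA_0,\dots,\cA_{T-1}$ be nonempty sets of bounded functions on $\cube X$ with $\log|\cA_a|\le N2^a$. There is a randomized procedure that maps bounded functions $g_0,\dots,g_{T-1}$ to bounded functions $h_0,\dots,h_{T-1}$ such that, for every bounded $f$,
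\[
\E\sum_{L<T}\|h_L-f\|^2\le\sum_{\ell<T}\|g_\ell-f\|^2+\sum_{a<T}\dist(f,\cA_a)^2+O(T\eta).
\]
The function $h_L$ is computed from $\cA_0,\dots,\cA_L$ and, for each $\ell\le L$, the values of $g_\ell$ at $N2^{L-\ell}(T/\eta)^{O(1)}$ random points chosen independently of the inputs. The time is polynomial in the total size of these data, with functions given as truth tables.
\end{lemma}

The second lemma says that an approximation with a short description may be taken to depend on few variables. For $\sigma\in\cube M$, write $F^\sigma(z)=F(\sigma_1z_1,\dots,\sigma_Mz_M)$.

\begin{lemma}\label{lem:names}
Let $F$ be bounded on $\cube M$ and let $\sigma$ be uniform. Let $H$ be a function on $\cube M$ that is determined by $\sigma$ and has at most $2^b$ possible outcomes. For all integers $k,p\ge1$ there is a set $J$ with $|J|\le pk$ such that
\[
\E\|H_J-F^\sigma\|^2\le\E\|H-F^\sigma\|^2+\frac{2b}p+\sum_{|S|>k}\hat F(S)^2 .
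\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:dict}]
It suffices to get error $O(2^{-u})\Phi_d(F)$, since we may then increase $u$ by a constant. By Lemma~\ref{lem:crude}, at a cost of $2^{-u}\Phi_d(F)$ we may assume $|V|\le n_0=2^{10du}$.

For each power of two $e\le d$ we construct random dictionaries $\cD^e_0,\cD^e_1,\dots$, where $\cD^e_a$ has size $m_e2^a$. They will satisfy, for every bounded $F$ on at most $n_0$ variables,
\begin{equation}\label{eq:ind}
\sum_{a\ge0}\E\dist(F,\cD^e_a[V])^2\le E_e\,\Phi_e(F),
\end{equation}
with
\begin{equation}\label{eq:rec}
m_1=2^{30u^2},\quad E_1=O(2^{-u}),\quad m_e\le m_{e/2}^2(e2^u)^{O(1)},\quad E_e\le2E_{e/2}+O(2^{-u}).
\end{equation}
For $e=1$, take $\cD^1_a=\mathcal L_{1,v}$ with $v=u+\lfloor\sqrt{a/30}\rfloor$ and apply \eqref{eq:crude}.

Now let $e\ge2$, and put $T=Ce^4u^2$ for a large constant $C$. For $a\ge T$ take $\cD^e_a=\mathcal L_{e,v}$ with $v=\lfloor\sqrt{a/15}/e\rfloor$. Each $v$ occurs $O(e^2v)$ times, and $v\ge\lfloor\sqrt{C/15}\,eu\rfloor$. So these terms contribute at most $2^{-u}\Phi_e(F)$ to \eqref{eq:ind}.

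For the terms $a<T$, put $\eta=2^{-u}/T$, $k=e\lceil\log(1/\eta)\rceil$ and $M=\min\{n_0,2^{10k}\}$. By Lemma~\ref{lem:crude}, averaging out all but $M$ coordinates of $F$ costs at most $\eta\Phi_e(F)$ per term. So we may assume $V=[M]$. (Dummy coordinates may be added, and later fixed to their best values.) The weight of $F$ above degree $k$ is at most $\eta\Phi_e(F)$.

Split $[M]$ at random into $X$ and $Y$, sample the dictionaries $\cD^{e/2}_a$, and let $\sigma$ be uniform. For each $\ell<T$ and $x\in\cube X$, let $g_\ell(x,\cdot)$ be the member of $\cD^{e/2}_\ell[Y]$ nearest to $F^\sigma(x,\cdot)$, with ties broken by a fixed rule. For each $y\in\cube Y$, apply Lemma~\ref{lem:row} to the functions $g_\ell(\cdot,y)$, with $\cA_a=\cD^{e/2}_a[X]$ and $N=m_{e/2}\log(4M+4)$. Use the same sample points for every $y$, and call the outputs $h_L(\cdot,y)$. By the induction hypothesis and Fact~\ref{fact:split}, applied to the fibers in both directions,
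\begin{equation}\label{eq:twoblock}
\E\sum_{L<T}\|h_L-F^\sigma\|^2\le2E_{e/2}\,\Phi_e(F)+O(2^{-u}).
\end{equation}

Let $\omega$ denote all the random choices except $\sigma$. They do not depend on $F$. Given $\omega$, the function $h_L$ is determined by the functions $g_\ell(x,\cdot)\in\cD^{e/2}_\ell[Y]$ at the sample points $x$. Hence it has a description of
\[
b=\sum_{\ell\le L}N2^{L-\ell}(T/\eta)^{O(1)}\cdot N2^\ell=N^22^L(T/\eta)^{O(1)}
\]
bits. Let $p=\lceil b/\eta\rceil$. Define $\cD^e_L$ to consist of all functions $H_J$, where $H$ is decoded from such a description and $|J|\le pk$, with values rounded towards zero to multiples of $\eta$. Its size is at most $b+pk\log(M+1)$, which gives the bound on $m_e$ in \eqref{eq:rec}.

For each $\omega$ and $L$, apply Lemma~\ref{lem:names} to $H=h_L$. The function $(H_J)^\sigma$ is, up to rounding, a copy of a member of $\cD^e_L$, and its distance from $F$ is $\|H_J-F^\sigma\|$. Thus
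\[
\E\dist(F,\cD^e_L[V])^2\le\E\|h_L-F^\sigma\|^2+O(\eta)\Phi_e(F).
\]
Summing over $L<T$ and using \eqref{eq:twoblock} gives the bound on $E_e$.

Solving \eqref{eq:rec} gives $\log m_d=O(du^2)$ and $E_d=O(d2^{-u})$. Let $\cD=\bigcup_{a<d}\cD^d_a$. It has size $2^{O(du^2)}$, and $\E\dist(F,\cD[V])^2\le(E_d/d)\Phi_d(F)$.

To list $\cD^e_a$ we need only the dictionaries $\cD^{e/2}_{a'}$ with $a'\le a$. So the construction involves only dictionaries of size $2^{O(du^2)}$ and truth tables on $2^{O(du^2)}$ variables. It takes time $2^m$ if $C_1$ is large enough.
\end{proof}

\section{Learning functions of low total influence}\label{sec:learn}

\subsection{Learning by repeated compression.}

All our results follow from one algorithm. It replaces an arbitrary bounded function by a small circuit, without moving much farther from any function of small weight $\Phi_d$.

\begin{theorem}[Compression]\label{thm:comp}
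Let $d$ be a power of two and let $u\ge1$ be an integer. There is a randomized algorithm that makes non-adaptive queries to a bounded function $G$ on $\cube n$, runs in time $\poly(n)\cdot2^{O(du^{12})}$, and outputs a circuit for a bounded function $H$. For every bounded $F$,
\[
\E\|H-F\|^2\le\|G-F\|^2+O(2^{-u})\,\Phi_d(F).
\]
\end{theorem}

The circuit for $H$ contains the answers to the queries and makes no further calls to $G$. The algorithm can therefore be iterated without the circuits growing. We first derive the results of the introduction, and then prove Theorem~\ref{thm:comp} in Section~\ref{sec:comp}.

\begin{proof}[Proof of Theorem~\ref{thm:agn}]
Let $f$ attain the minimum, and call its error $\mathrm{opt}$. Let $d$ be the least power of two with $d\ge4K/\eps$, and put $F=U_\rho f$ with $\rho=d/(d+1)$. Then $\Inf(F)\le K$, so $\Phi_d(F)\le3$. Also
\[
\E|f-F|=1-\ip fF=\sum_S(1-\rho^{|S|})\hat f(S)^2\le K/d\le\eps/4 .
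\]
Let $\alpha=\eps/6$, and choose $u=O(\log(1/\eps))$ so that the error term in Theorem~\ref{thm:comp} is at most $\alpha^2$.

Set $H_0=0$. Obtain $H_{i+1}$ by clipping $H_i+\alpha g$ to $[-1,1]$ and compressing the result with fresh randomness. Then
\[
\E\|H_{i+1}-F\|^2\le\E\|H_i-F\|^2-2\alpha\E\ip g{F-H_i}+2\alpha^2 .
\]
Let $\bar H$ be the average of $H_i$ over $0\le i<\lceil\alpha^{-2}\rceil$. Summing the inequality gives $\E\ip g{F-\bar H}\le3\alpha/2=\eps/4$.

Output $h=\sign(\bar H-\theta)$ for a uniform $\theta\in[-1,1]$. Then $\E\ip gh\ge\ip gf-\eps/2$, so the expected error of $h$ is at most $\mathrm{opt}+\eps/4$. By Markov's inequality, the error is at most $\mathrm{opt}+\eps/2$ with probability at least $\eps/4$. Repeat $O(1/\eps)$ times, and keep the hypothesis that does best on $\poly(1/\eps)$ fresh random points. All query points depend only on the random bits.
\end{proof}

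\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $k=\lceil1/\eps\rceil$. The function $f(x^1)\cdots f(x^k)$ on $kn$ variables has total influence at most $kK$. By Theorem~\ref{thm:agn}, in time $\poly(n)2^{O(kK)}$ we find a circuit $h$ that computes it with error at most $1/100$.

Let $e(x^1,\dots,x^k)$ indicate an error of $h$. Put $e_i(x)=\E[e\mid x^i=x]$ and $\bar e=\frac1k\sum_ie_i$. The functions $e_i(x^i)-\E e$ are orthogonal projections of $e$ onto mutually orthogonal subspaces. Therefore
\[
\Var(\bar e)\le\frac1k\sum_i\Var(e_i)\le\frac{\Var(e)}k\le\frac1{100k}.
\]
Since $\E\bar e\le1/100$, Chebyshev's inequality gives $\Pr[\bar e(x)\ge1/4]\le\eps/5$.

Choose a random $i$ and random points $x^j$ for $j\ne i$, and query $f$ at these points. The vote $h(x^1,\dots,x^{i-1},x,x^{i+1},\dots,x^k)\prod_{j\ne i}f(x^j)$ differs from $f(x)$ with probability $\bar e(x)$. If $\bar e(x)<1/4$, the majority of $O(\log k)$ independent votes is wrong with probability at most $\eps/100$. By Markov's inequality, with probability at least $0.98$ the majority circuit has error at most $\eps/5+\eps/2$.
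\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:circ}]
By Friedgut's theorem \cite{Fri98}, $f$ is $\eps/12$-close to a function of a set $J$ of $2^{O(K/\eps)}$ coordinates. A random fiber $f|_{J,y}$ has expected distance at most $\eps/6$ from $f$, and expected total influence at most $K$. Some fiber is therefore $\eps/2$-close to $f$ and has total influence at most $3K$. Apply Theorem~\ref{thm:main} to it with error $\eps/2$.
\end{proof}

\subsection{The compression algorithm.}\label{sec:comp}

\noindent{\bf Overview of the arguments.}
Let the time budget be $2^{O(\Lambda)}$. We split the coordinates at random into about $\Lambda/\log\Lambda$ blocks. For each block in turn, we replace every fiber by its projection onto the convex hull of a dictionary. A projection reads $\poly(\Lambda)$ values of the fiber, so the final function is determined by the values of $G$ on a grid of size $2^{O(\Lambda)}$. The blocks are small enough that the dictionary of Theorem~\ref{thm:dict} can be searched exhaustively.

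Done in this way, every block contributes a constant error. Halving a block recursively makes its error negligible, but takes more queries than we can afford in every block. We therefore process a sequence of $T=\Lambda$ inputs. The part of an input that the dictionary captures is passed on at once. The remainder is sent to the two halves of the block and is passed on $\Delta$ steps later. A query that is $\Delta$ steps old is charged only $2^{-\Delta}$, so the halves add little to the query count. The key fact, Lemma~\ref{lem:delay}, is that the delay costs only $\Delta$ times the error of the dictionary \emph{in total}, however large $T$ is.

\paragraph*{Useful tools.}
Fix a dictionary $\cD$ of size $m$ and a number $0<\beta<1$, and write $U=U_{1-\beta}$. For $V\subseteq[n]$ define
\[
\cK_V=\conv\{\pm U\phi:\phi\in\cD[V]\},\qquad\|g\|_\cK=\max_{\psi\in\cK_V}\ip\psi g .
\]
We omit $V$ when it is clear. Members of $\cK_V$ are bounded, and their fibers on $X\subseteq V$ lie in $\cK_X$. Hence
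\begin{equation}\label{eq:norm}
\|g\|_\cK\le\E|g|\qquad\text{and}\qquad\|g\|_\cK\le\E_y\big\|g|_{X,y}\big\|_\cK .
\end{equation}
For bounded $F$ we have $\|F-UF\|^2\le\beta\Inf(F)$, and $U$ is a contraction. So for every $\phi$,
\begin{equation}\label{eq:smooth}
\|F-U\phi\|^2\le2\|F-\phi\|^2+2\beta\Inf(F).
\end{equation}

Projections onto multiples of $\cK_V$ can be computed from few queries. The proof is in Appendix~\ref{ap:proj}.

\begin{lemma}\label{lem:proj}
Let $R\ge\max\{2,m,1/\beta,\log n\}$ and $0<\lambda\le R$. Given a function $g$ on $\cube V$ bounded by $R$, a randomized algorithm finds $s\in\lambda\cK_V$ whose \emph{gap}
\[
\gamma=\max_{\psi\in\lambda\cK_V}\ip{\psi-s}{g-s}\ge0
\]
satisfies $\E\gamma\le1/R$. It makes at most $R^{C_2}$ non-adaptive queries, where $C_2$ is an absolute constant. Finding $s$ and evaluating it at a point take time $\poly(n)R^{O(m)}$.
\end{lemma}

\begin{definition}[Filters]
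Fix a horizon $T$. A \emph{filter} on $V$ is a randomized algorithm that maps functions $g_1,\dots,g_T$ on $\cube V$ to functions $h_1,\dots,h_T$ on $\cube V$. Once its random bits are fixed, $h_L(x)$ is computed from $x$ and the values of each $g_\ell$, $\ell\le L$, on a set $Q_{L,\ell}$. These sets depend only on the random bits, and not on $x$ or on the inputs. The filter has
\begin{itemize}
\item \emph{load} $N$ if $\sum_{\ell\le L}2^{\ell-L}|Q_{L,\ell}|\le N$ for all $L$;
\item \emph{time} $\tau$ if $h_L(x)$ is computed in $\tau2^L$ steps;
\item \emph{loss} $\cE$ at $F$ if $\E\sum_{L\le T'}\big(\|h_L-F\|^2-\|g_L-F\|^2\big)\le\cE$ for all $T'\le T$ and all inputs that it accepts.
\end{itemize}
\end{definition}

Filters on disjoint sets $X$ and $Y$ can be put \emph{in series}. Apply the first filter to every fiber on $X$, with the same random bits for all fibers. Then apply the second, with independent bits, to every fiber of the result on $Y$. This is a filter on $X\cup Y$, with query sets
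\[
Q_{L,\ell}=\bigcup_{\ell\le\ell'\le L}Q^{(1)}_{\ell',\ell}\times Q^{(2)}_{L,\ell'} .
\]
It has load $N_1N_2$ and time $\tau_2+N_2\tau_1$. Its loss at $F$ is at most the sum of the average losses of the two filters at the corresponding fibers of $F$.

\medskip\noindent{\bf Delaying the remainder.}
The following deterministic inequality is the heart of the algorithm.

\begin{lemma}\label{lem:delay}
For $1\le\ell\le T'$ let $g_\ell=s_\ell+r_\ell$, where $s_\ell\in\lambda\cK$ has gap $\gamma_\ell=\max_{\psi\in\lambda\cK}\ip{\psi-s_\ell}{r_\ell}$. Let $r'_\ell$ be arbitrary functions, with $r'_\ell=0$ for $\ell\le0$. For an integer $\Delta\ge1$ put $h_L=s_L+r'_{L-\Delta}$. Then for every $F$,
\begin{align*}
\sum_{L\le T'}\big(\|h_L-F\|^2-\|g_L-F\|^2\big)\le{}&\Delta\dist(F,\lambda\cK)^2+2\sum_{\ell\le T'}\gamma_\ell\\
&+\sum_{1\le\ell\le T'-\Delta}\big(\|r'_\ell-F\|^2-\|r_\ell-F\|^2+2\lambda\|r'_\ell-r_\ell\|_\cK\big).
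\end{align*}
\end{lemma}

\begin{proof}
Expanding the squares shows that the $L$-th term on the left is $A_L-B_L$, where
\[
A_L=\|r'_{L-\Delta}-F\|^2+2\ip{s_L}{r'_{L-\Delta}},\qquad B_L=\|r_L-F\|^2+2\ip{s_L}{r_L}.
\]
For $1\le\ell\le T'-\Delta$ we pair $A_{\ell+\Delta}$ with $B_\ell$. Since $s_{\ell+\Delta}\in\lambda\cK$,
\[
\ip{s_{\ell+\Delta}}{r'_\ell}\le\ip{s_{\ell+\Delta}}{r_\ell}+\lambda\|r'_\ell-r_\ell\|_\cK\le\ip{s_\ell}{r_\ell}+\gamma_\ell+\lambda\|r'_\ell-r_\ell\|_\cK .
\]
So $A_{\ell+\Delta}-B_\ell$ is at most $2\gamma_\ell$ plus the $\ell$-th term of the last sum in the statement.

There remain $\min\{\Delta,T'\}$ terms $A_L$, each equal to $\|F\|^2$, and equally many terms $B_\ell$. Let $\psi$ be the point of $\lambda\cK$ nearest to $F$. For each remaining $\ell$,
\[
\|F\|^2-B_\ell=2\ip{F-s_\ell}{r_\ell}-\|r_\ell\|^2\le2\gamma_\ell+2\ip{F-\psi}{r_\ell}-\|r_\ell\|^2\le2\gamma_\ell+\|F-\psi\|^2 .\qedhere
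\]
\end{proof}

\medskip\noindent{\bf The filter for one block.}
Fix a depth $j^*\ge0$ and a number
\[
R_0\ge\max\{20,\ m,\ 1/\beta,\ \log n,\ T,\ 2^{j^*+1}\}.
\]
For $0\le j\le j^*$ and $R_0^{6^j}\le R\le R_0^{30^j}$ we define a filter $\mathsf A_j(R)$ on any $V\subseteq[n]$. It accepts inputs bounded by $R$, and its outputs are bounded by $R^5$.
\begin{enumerate}
\item Apply Lemma~\ref{lem:proj} to each $g_\ell$, with both of its parameters equal to $R^3$. This gives $s_\ell\in R^3\cK_V$ with $\E\gamma_\ell\le R^{-3}$. Put $r_\ell=g_\ell-s_\ell$.
\item If $j=j^*$, output $h_L=s_L$.
\item Otherwise split $V$ at random into $X$ and $Y$. Put $\mathsf A_{j+1}(R^6)$ on $X$ in series with $\mathsf A_{j+1}(R^{30})$ on $Y$, and let $(r'_\ell)$ be their output on the input $(r_\ell)$. Set $\Delta=\lceil\log(8R^{108C_2})\rceil$, and output $s_L+r'_{L-\Delta}$ clipped to $[-R^5,R^5]$.
\end{enumerate}
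In step 3, each $r_\ell$ is bounded by $R^6$, and the outputs of the first filter are bounded by $R^{30}$. So both filters accept their inputs.

Let $\Delta_j=O(30^j\log R_0)$ be the largest delay used at depth $j$, and let $\lambda^*=R_0^{6^{j^*}}$. For bounded $F$ define
\begin{align*}
\cE_{j^*}(F)&=T\dist(F,\lambda^*\cK)^2+1/R_0,\\
\cE_j(F)&=\Delta_j\dist(F,\cK)^2+1/R_0+2\E\cE_{j+1}(F|_{X,y})\qquad(j<j^*).
\end{align*}
Here $X$ contains each coordinate independently with probability $1/2$, and $y$ is uniform. Note that $\cE_j(0)\le2^{j^*+1}/R_0\le1$.

\begin{lemma}\label{lem:block}
The filter $\mathsf A_j(R)$ has the following properties.
\begin{itemize}
\item[(i)] It has load $2R^{3C_2}$.
\item[(ii)] It has loss $\cE_j(F)$ at every bounded $F$.
\item[(iii)] For every accepted input and every $L$, $\E\|h_L-g_L\|_\cK\le3/R$.
\end{itemize}
\end{lemma}

\begin{proof}
We use downward induction on $j$. The definition of the gap gives $R^3\|r_\ell\|_\cK=\ip{s_\ell}{r_\ell}+\gamma_\ell$. Also $\ip{s_\ell}{r_\ell}\le\|g_\ell\|^2/4\le R^2/4$. Therefore
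\begin{equation}\label{eq:res}
\E\|r_\ell\|_\cK\le\frac1{2R}.
\end{equation}
For $j=j^*$, part (i) is immediate and part (iii) is \eqref{eq:res}. Part (ii) is Lemma~\ref{lem:delay} with $\Delta=T$, because $R^3\ge\lambda^*$ and $2TR^{-3}\le1/R_0$. Now let $j<j^*$.

(i) Put $q=R^{3C_2}$. The series composition in step 3 has load $4R^{108C_2}\le2^{\Delta-1}$. Each of its queries to $r_\ell$ needs at most $q+1$ values of $g_\ell$. Counting also the queries for $s_L$, the load is at most $q+(q+1)/2\le2q$.

(ii) By \eqref{eq:norm} and part (iii) for the two smaller filters,
\begin{equation}\label{eq:child}
\E\|r'_\ell-r_\ell\|_\cK\le3R^{-6}+3R^{-30}\le6R^{-6}.
\end{equation}
Let $\tilde h_L=s_L+r'_{L-\Delta}$ be the output before clipping. Apply Lemma~\ref{lem:delay} with $\lambda=R^3$ and take expectations. The gaps and the terms \eqref{eq:child} contribute at most $14TR^{-3}\le1/R_0$. The sum of $\|r'_\ell-F\|^2-\|r_\ell-F\|^2$ is bounded by the loss of the series composition, which is at most $2\E\cE_{j+1}(F|_{X,y})$. So (ii) holds for $\tilde h$, and clipping preserves it.

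(iii) The bound just proved, at $F=0$, gives $\E\|\tilde h_L\|^2\le TR^2+1\le2R^3$. So clipping changes $\tilde h_L$ by at most $2R^3/R^5$ in expected $L_1$ norm. Moreover
\[
\tilde h_L-g_L=(r'_{L-\Delta}-r_{L-\Delta})+r_{L-\Delta}-r_L,
\]
where terms with index at most $0$ are zero. By \eqref{eq:norm}, \eqref{eq:res} and \eqref{eq:child}, we get $\E\|h_L-g_L\|_\cK\le2R^{-2}+6R^{-6}+R^{-1}\le3/R$.
\end{proof}

To bound the time, let $R^*=R_0^{30^{j^*}}$. Every projection takes time $\tau^*=\poly(n)(R^*)^{O(m)}$, and every filter has load $N^*=(R^*)^{O(1)}$. In computing $h_L$, step 3 makes at most $2^L$ queries to the functions $r_\ell$. So the times at consecutive depths satisfy $\tau_j\le O(\tau^*)+(1+N^*)\tau_{j+1}$. It follows that $\mathsf A_0(R_0)$ has time
\begin{equation}\label{eq:time}
\poly(n)\,(R^*)^{O(m+j^*)}.
\end{equation}
Bit lengths cause no difficulty. We round the values of $G$ to $O(u)$ bits, which is absorbed in the error term of Theorem~\ref{thm:comp}, and each projection rounds its estimates.

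\medskip\noindent{\bf From one block to the whole cube.}

\begin{proof}[Proof of Theorem~\ref{thm:comp}]
The algorithm samples a dictionary and splits $[n]$ at random into $B$ blocks. It puts $B$ independent copies of $\mathsf A_0(R_0)$ in series, one for each block, and clips to $[-1,1]$ after each of them. It feeds in $g_1=\dots=g_T=G$ and returns $H=\frac1T\sum_Lh_L$. The circuit for $H$ contains the dictionary, the random bits and the answers to the queries.

The composed filter has load $R_0^{O(B)}$. By \eqref{eq:time}, once the dictionary is sampled, the total running time is
\begin{equation}\label{eq:total}
\poly(n)\cdot2^{O(T)}R_0^{O(B)}(R^*)^{O(m+j^*)}.
\end{equation}

We will have $B2^{j^*}=d$ and $\beta=1/R_0$. Let $F_j$ be a random fiber of $F$ on a set that contains each coordinate independently with probability $1/(B2^j)$. Write $\Phi=\Phi_d(F)$. By convexity and Lemma~\ref{lem:block}(ii),
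\begin{equation}\label{eq:loss}
\E\|H-F\|^2-\|G-F\|^2\le\frac BT\sum_{j<j^*}2^j\Delta_j\E\dist(F_j,\cK)^2+d\,\E\dist(F_{j^*},\lambda^*\cK)^2+\frac{2d}{R_0}.
\end{equation}
Fact~\ref{fact:split} gives $\E\Phi_{2^{j^*-j}}(F_j)=\Phi$, and in particular $\E\Inf(F_j)\le2^{j^*}\Phi$.

The dictionary will contain the parity of $v$ variables, for an integer $v$ with $\lambda^*\ge2^{6v^2}$. The copies of this parity include all characters of degree at most $v$. Apply Lemma~\ref{lem:crude} to $F_{j^*}$ with $d=1$. It gives a polynomial $\phi$ of degree at most $v$, with at most $2^{11v^2}$ terms and $\|\phi\|\le1$. By Cauchy--Schwarz, $\sum_S|\hat\phi(S)|\le\lambda^*$, so $U\phi\in\lambda^*\cK$. By \eqref{eq:smooth},
\begin{equation}\label{eq:leaf}
\E\dist(F_{j^*},\lambda^*\cK)^2\le2(2^{-v}+\beta)\Phi .
\end{equation}

It remains to choose the parameters. Let $d'$ be the least power of two with $d'\ge d$ and $d'u^2\ge\log n$. Put $\Lambda=d'u^2\le du^2+2\log n$ and $\kappa=\log\Lambda$. Let $C_3$ be a sufficiently large constant.

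\smallskip\noindent\emph{Case 1: $\kappa\ge C_3u^4$.}
This is the main case. Replace $d$ by $d'$, which can only decrease $\Phi$. Let $c=2^{j^*}$ be the largest power of two with $C_1cu^2\le\kappa/3$. Then $\sqrt\kappa\le c\le\min\{\kappa,d\}$. Set
\[
B=d/c=O(\Lambda/\kappa),\qquad T=\Lambda,\qquad R_0=\Lambda^3,\qquad v=\lceil2\kappa\rceil .
\]
We have $\log\lambda^*=3\kappa c^{\log6}\ge3\kappa^{2.25}\ge6v^2$, as required.

For each $j<j^*$, sample the dictionary of Theorem~\ref{thm:dict} with parameters $c/2^j$ and $u_j=\lfloor u2^{j/2}\rfloor$. Each has size at most $2^{C_1cu^2}\le\Lambda^{1/3}$. Let $\cD$ be their union together with the parity. It has size $m\le\sqrt\Lambda$ and is sampled in time $2^{O(\Lambda)}$. Since $\log R^*\le3\kappa c^5\le3\kappa^6$, the time \eqref{eq:total} is $\poly(n)2^{O(\Lambda)}=\poly(n)2^{O(du^2)}$, with the original value of $d$.

By Theorem~\ref{thm:dict} and \eqref{eq:smooth}, $\E\dist(F_j,\cK)^2\le2(2^{-u_j}+\kappa\Lambda^{-3})\Phi$ for $j<j^*$. Also $B\Delta_j/T=O(30^j)$ and $u_j\ge u+2^{j/2}-2$. So the first term on the right of \eqref{eq:loss} is at most
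\[
O(\Phi)\sum_{j<j^*}60^j\big(2^{-u_j}+\kappa\Lambda^{-3}\big)=O(\Phi)\big(2^{-u}+\kappa^7\Lambda^{-3}\big).
\]
By \eqref{eq:leaf}, the other two terms are $O(\Phi/\Lambda)$. Since $\Lambda\ge2^u$, the total is $O(2^{-u})\Phi$.

\smallskip\noindent\emph{Case 2: $\kappa<C_3u^4$.}
Here $\log d$ and $\log\log n$ are $O(u^4)$, and no delays are needed. Keep $d$, and set
\[
j^*=0,\qquad T=1,\qquad B=d,\qquad v=u+\log d,\qquad R_0=\max\{2^{6v^2},\log n\}.
\]
Let $\cD$ consist of the parity alone, so $m=v=O(u^4)$ and $\log R_0=O(u^8)$. The time \eqref{eq:total} is $\poly(n)2^{O(du^8+u^{12})}$. By \eqref{eq:leaf}, the right-hand side of \eqref{eq:loss} is $O(d2^{-v})\Phi=O(2^{-u})\Phi$.
\end{proof}

\begin{remark}[What remains open]
Our hypotheses are not sparse polynomials, and the argument does not prove the Fourier Entropy--Influence conjecture. The learner is not proper. Unlike the algorithm of \cite{BT96}, it uses membership queries, which is the model of the lower bound in \cite{BCOST15}. A version of Theorem~\ref{thm:main} for random examples would learn functions of $\log n$ unknown variables in polynomial time, a well-known open problem \cite{MOS04}.
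\end{remark}

\appendix
\section{Proofs}

\subsection{Proof of Lemma~\ref{lem:crude}.}\label{ap:crude}

Since $(1+1/d)^d\ge2$, the weight above degree $k$ is at most $2^{-v}\sum_S(1+1/d)^{|S|}\hat F(S)^2$.

Let $M=2^{10k}$. Let $J$ consist of the $M$ coordinates with the largest $\|D_iF\|_1$, or of all coordinates if there are fewer. Then $\|D_iF\|_1\le\Inf(F)/M$ for $i\notin J$. Hypercontractivity \cite[Chapter 9]{OD14} says that the part of any function $g$ of degree at most $k$ has squared norm at most $3^k\|g\|_{4/3}^2$. For bounded $g$ this is at most $3^k\|g\|_1^{3/2}$. So the weight $W$ of $F$ on sets $S\not\subseteq J$ with $|S|\le k$ satisfies
\[
W\le3^k\sum_{i\notin J}\|D_iF\|_1^{3/2}\le3^k\Inf(F)^{3/2}M^{-1/2}.
\]
Since $W\le1$,
\[
W\le W^{2/3}\le(9^k/M)^{1/3}\Inf(F)\le4^{-k}\Inf(F)\le2^{-v}\Inf(F)/d .
\]
Adding the two bounds proves the first claim. The family has at most $(M+1)^k\le2^{11k^2}$ members.\qed

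\subsection{Proof of Lemma~\ref{lem:row}.}\label{ap:row}

Replace each $\cA_a$ by $\bigcup_{a'\le a}\cA_{a'}$, which at most doubles $N$. Put $w=\eta/T$. We build subspaces $W_0\subseteq\dots\subseteq W_{T-1}$, starting from $W=\{0\}$. Write $P_W$ for the orthogonal projection onto $W$, and $P_W^\perp=I-P_W$.

Stage $L$ proceeds in rounds. In each round we estimate $\ip{P_W^\perp\phi}{g_\ell}$ for all $\ell\le L$ and all $\phi\in\cA_{L-\ell}$. If some estimate has absolute value at least $2w$, we add that $\phi$ to $W$ and begin another round. Otherwise we set $W_L=W$ and end the stage. We allow at most $T/w^2$ additions in total.

The variable $(P_W^\perp\phi)(x)g_\ell(x)$ has second moment at most $1$. We use the median-of-means estimator with $N2^{L-\ell}(T/\eta)^{O(1)}$ fresh points for $g_\ell$ in each round. With probability at least $1-\eta$, all estimates in all rounds are then accurate to within $w$. The complementary event contributes at most $4T\eta$ to the left-hand side of the lemma, so assume that they are.

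Each addition increases some $\|P_Wg_\ell\|^2$ by at least $w^2$. Since $\sum_\ell\|P_Wg_\ell\|^2\le T$, the limit on additions never blocks one. Writing $P_L=P_{W_L}$, we therefore have
\[
|\ip{P_L^\perp\phi}{g_\ell}|\le3w\qquad(\ell\le L,\ \phi\in\cA_{L-\ell}).
\]
Put $P_T=I$ and $Q_t=P_{t+1}-P_t$ for $0\le t<T$. The $Q_t$ project onto mutually orthogonal subspaces, and $|\ip{Q_t\phi}{g_\ell}|\le6w$ for $\phi\in\cA_{t-\ell}$. Let $f_a$ be the member of $\cA_a$ nearest to $f$. Then
\begin{align*}
\|P_\ell g_\ell-f\|^2-\|g_\ell-f\|^2
&=\sum_{t\ge\ell}\big(2\ip{Q_tg_\ell}f-\|Q_tg_\ell\|^2\big)\\
&\le\sum_{t\ge\ell}\big(12w+2\ip{Q_tg_\ell}{f-f_{t-\ell}}-\|Q_tg_\ell\|^2\big)\\
&\le\sum_{t\ge\ell}\big(12w+\|Q_t(f-f_{t-\ell})\|^2\big).
\end{align*}
Sum over $\ell$ and group the terms by $a=t-\ell$. Since $\sum_t\|Q_t(f-f_a)\|^2\le\|f-f_a\|^2$, the total is at most $\sum_a\|f-f_a\|^2+12T\eta$.

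It remains to estimate $P_Lg_L$. Let $(\psi_i)$ be an orthonormal basis of $W_L$, and let $x$ be uniform. The function $g_L(x)\sum_i\psi_i(x)\psi_i$ has mean $P_Lg_L$ and expected squared norm at most $\dim W_L\le T/w^2$. It is $g_L(x)$ times a multiple of a column of the matrix of $P_L$, so it can be computed by rational linear algebra. Its average over $\lceil T/(w^2\eta)\rceil$ fresh points is an unbiased estimate of $P_Lg_L$ with mean squared error at most $\eta$. Let $h_L$ be this average clipped to $[-1,1]$. Only stages $0,\dots,L$ are needed to compute it.\qed

\subsection{Proof of Lemma~\ref{lem:names}.}\label{ap:names}

Draw independent sets $S_1,\dots,S_p$. Each equals $S$ with probability $\hat F(S)^2$ for $1\le|S|\le k$, and is empty otherwise. Put $J_i=S_1\cup\dots\cup S_i$. For every choice of these sets, the chain rule for mutual information (in nats) gives
\[
\sum_{i<p}I(\sigma_{S_{i+1}};H\mid\sigma_{J_i})=I(\sigma_{J_p};H)\le b .
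\]
Taking expectations, we find $i<p$ and a value $J$ of $J_i$ such that
\[
\sum_{|S|\le k}\hat F(S)^2\,I(\sigma_S;H\mid\sigma_J)\le b/p .
\]
Let $\chi_S(\sigma)=\prod_{i\in S}\sigma_i$ and $\mu_S=\E[\chi_S(\sigma)\mid H,\sigma_J]$. If $S\not\subseteq J$, then $\chi_S(\sigma)$ is a uniform sign given $\sigma_J$. Pinsker's inequality then gives $\E\mu_S^2\le2I(\sigma_S;H\mid\sigma_J)$. Therefore
\begin{align*}
\E\big[\|H_J-F^\sigma\|^2-\|H-F^\sigma\|^2\big]
&=\E\sum_{S\not\subseteq J}\big(2\hat H(S)\hat F(S)\mu_S-\hat H(S)^2\big)\\
&\le\sum_{S\not\subseteq J}\hat F(S)^2\E\mu_S^2\le\frac{2b}p+\sum_{|S|>k}\hat F(S)^2 .
\end{align*}
This proves the lemma.\qed

\subsection{Proof of Lemma~\ref{lem:proj}.}\label{ap:proj}

Put $\theta=R^{-9}$. We first find the relevant coordinates. Let $\iota_i=\sum_{S\ni i}(1-\beta)^{|S|}\hat g(S)^2$, so that $\sum_i\iota_i\le\|g\|^2/\beta\le R^3$.

Let $x$ be uniform, and let $Z$ contain each coordinate independently with probability $\beta$. Obtain $x'$ from $x$ by resampling the coordinates in $Z$. Then $\E[g(x)g(x')\mid Z]=\sum_{S\cap Z=\emptyset}\hat g(S)^2$, and consequently
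\[
\E\big[g(x)g(x')\,(1-\beta^{-1}\mathbf 1[i\in Z])\big]=\iota_i .
\]
The variable in brackets is bounded by $R^3$, and $\log n\le R$. So $R^{O(1)}$ pairs of queries estimate all the $\iota_i$ to within $\theta/4$, except with probability $R^{-6}/2$. Let $J$ be the set of coordinates whose estimate is at least $\theta/2$. Then $|J|\le4R^3/\theta$, and $\iota_i<\theta$ for $i\notin J$. (If $J$ is larger than this, output $s=0$.)

A copy $\phi\in\cD[V]$ depends on at most $m$ coordinates. So Cauchy--Schwarz gives $|\ip{U\phi-(U\phi)_J}g|\le\sqrt{m\theta}$. It follows that every $\psi\in\lambda\cK_V$ satisfies
\begin{equation}\label{eq:junta}
\psi_J\in\lambda\cK_J\qquad\text{and}\qquad|\ip{\psi-\psi_J}g|\le R\sqrt{m\theta}\le R^{-3}.
\end{equation}

The set $\lambda\cK_J$ is the convex hull of $R^{O(m)}$ explicit functions $\psi_i$, each of at most $m$ variables. Compute their inner products exactly. Since $m\le R$, a fresh sample of $R^{O(1)}$ uniform points gives numbers $b_i$ with $|b_i-\ip{\psi_i}g|\le\theta$ for all $i$, except with probability $R^{-6}/2$. The sample does not depend on $J$, and the $b_i$ may be taken to have $O(\log R)$ bits.

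Minimize $\frac12\|\sum_i\alpha_i\psi_i\|^2-\sum_i\alpha_ib_i$ over probability vectors $\alpha$, and output $s=\sum_i\alpha_i\psi_i$. This is a convex quadratic program, so it can be solved exactly in time polynomial in its size \cite{KTK80}. At the optimum,
\[
b_i-\ip{\psi_i}s\le\sum_{i'}\alpha_{i'}\big(b_{i'}-\ip{\psi_{i'}}s\big)\qquad\text{for all }i .
\]
Hence $\ip{\psi_i-s}{g-s}\le2\theta$ for all $i$. Since $s$ depends only on the coordinates in $J$, every $\psi\in\lambda\cK_V$ satisfies
\[
\ip{\psi-s}{g-s}=\ip{\psi_J-s}{g-s}+\ip{\psi-\psi_J}g\le2\theta+R^{-3}
\]
by \eqref{eq:junta}. If some estimate fails, we still have $s\in\lambda\cK_V$, and so $\gamma\le4R^2$. Thus $\E\gamma\le2R^{-9}+R^{-3}+4R^{-4}\le1/R$.\qed

\end{document}
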